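# Cutoff for the random walk Metropolis algorithm on log-concave targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random walk Metropolis has a total variation cutoff on smooth, well-conditioned log-concave targets in dimension $n\to\infty$. No product structure is assumed. The cutoff time is of order $n\log n$ and the window is $O(n)$. For product targets we determine the mixing time up to $O(n)$. Its leading constant is not in general the one suggested by the classical diffusion limit: for the standard Gaussian it is minimized at acceptance rate $0.355$, rather than $0.234$. The starting point is the observation of Jourdain, Lelièvre and Miasojedow that the accept/reject step is a mean-field interaction.

## 1. Introduction

Let $\pi\propto e^{-U}$ on $\mathbb R^n$, where $U\in C^3$ has its minimum at $0$ and
$$m\,\mathrm{Id}\preceq\nabla^2U\preceq L\,\mathrm{Id},\qquad |\nabla\Delta U|\le M\sqrt n,\tag{H}$$
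with $m>0$. The last condition holds for product targets with bounded third derivative. It also holds for $U(x)=\frac m2|x|^2+\sum_k f_k((\mathsf Xx)_k)$ when the $f_k'''$ and the operator norm of the matrix $\mathsf X$ are uniformly bounded, as in Bayesian logistic regression.

The random walk Metropolis (RWM) kernel $P$ proposes $y\sim N(x,\ell^2\mathrm{Id}/n)$ and accepts with probability $1\wedge e^{U(x)-U(y)}$. Put
$$t_x(\varepsilon)=\min\{k:\mathrm{TV}(P^k(x,\cdot),\pi)\le\varepsilon\},\qquad t_E(\varepsilon)=\sup_{x\in E}t_x(\varepsilon).$$
*Cutoff* means that $t(\varepsilon)/t(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1/2)$.

### Previous results

*Mixing bounds.* Andrieu, Lee, Power and Wang [1] proved that for strongly convex smooth $U$ the spectral gap is of order $1/n$, and that the mixing time from suitable starts is $O(n\log n)$. These bounds do not determine the constant or the width of the transition.

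*Scaling limits.* For product targets, Roberts, Gelman and Gilks [2] obtained the stationary diffusion limit and the $0.234$ rule. Jourdain, Lelièvre and Miasojedow [3] obtained a McKean–Vlasov limit out of equilibrium, and proved in [4] that this limit converges exponentially. These limits describe finitely many coordinates for $O(n)$ steps. The complexity bound derived from [2] in [5] concerns one coordinate in a weak metric. Papp and Sherlock [6] obtained scaling limits for couplings of RWM on Gaussian targets.

*Cutoff.* For log-concave targets, Salez [7] showed that Peres's product condition (mixing time $\gg$ relaxation time) implies cutoff for the Langevin diffusion. Pedrotti and Salez [8] proved the same for the proximal sampler. Pedrotti [9] gave criteria beyond non-negative curvature. The contraction and regularization estimates that these arguments require were not available for RWM. Metropolis chains need not have cutoff: the independence sampler started from its proposal has none [10].

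To my knowledge, neither cutoff nor the sharp mixing time of RWM was known, even for the standard Gaussian.

### New results

**Theorem 1.** *Fix $m,L,M,\ell$ and $R>m^{-1/2}$, and let $\mathcal B=\{|x|\le R\sqrt n\}$. There is a constant $C$ such that the following hold for every $\varepsilon\in(0,1/2)$, every $n\ge n_0(\varepsilon)$ and every $U$ satisfying (H).*

*(a) For every $x\in\mathcal B$,*
$$t_x(\varepsilon)-t_x(1-\varepsilon)\le Cn\log(1/\varepsilon),\qquad t_x(\varepsilon)\le Cn\log n .$$

*(b) We have $t_x(1-\varepsilon)\ge C^{-1}n\log n$ on a subset of $\mathcal B$ of $\pi$-measure $1-o(1)$.*

*Hence there is cutoff from the worst start in $\mathcal B$, from typical starts, and from any starts in $\mathcal B$ satisfying the product condition $t_x(1/2)/n\to\infty$.*

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and set
$$\theta(u)=u\Big(\frac{\varphi(u)}{\Phi(-u)}-u\Big).$$
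For $U(x)=\sum_iV(x_i)$, let $\nu\propto e^{-V}$, $I=\nu(V'^2)$ and $u=\ell\sqrt I/2$. Define
$$h(\ell)=2\ell^2\Phi(-u),\qquad \lambda(\ell)=\inf_{f\in H^1(\nu)}\frac{\nu(f'^2)-\theta(u)\,\nu(V'f')^2/I}{\operatorname{Var}_\nu f}.$$

**Theorem 2.** *Let $V\in C^3(\mathbb R)$ satisfy $V'(0)=0$, $m\le V''\le L$ and $|V'''|\le M$. For all fixed $a\ge a_0(V,\ell)$ and $\varepsilon\in(0,1)$,*
$$t_{[-a,a]^n}(\varepsilon)=\frac{n\log n}{h(\ell)\lambda(\ell)}+O(n).$$

The $0.234$ rule maximizes $h$ alone. The limiting acceptance rate is $2\Phi(-u)$.

**Corollary 3.** *Every maximizer of $h\lambda$ has acceptance rate between $2\Phi(-u_1)\approx0.234$ and $2\Phi(-u_2)\approx0.355$, where $u_1$ maximizes $u^2\Phi(-u)$ and $\theta(u_2)=1/2$. For the standard Gaussian, $\lambda=\min\{1,2(1-\theta)\}$ and the unique optimum is $u_2$. The mixing time is about $0.82\,n\log n$ at $u_2$, and about $0.90\,n\log n$ at $u_1$.*

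### Method

The key idea of [3] is that acceptance depends on the state essentially through two averages, here $|\nabla U|^2/n$ and $\Delta U/n$. We use it to couple the whole vector of accepted states, with $O(1)$ Euclidean error, to a Langevin diffusion whose temperature is a function of these averages.

The temperature feedback is as strong as the convexity, so the usual contraction argument does not apply. Near equilibrium, the feedback cancels to first order in the quantity
$$|x-y|^2+\frac\kappa n\big(U(x)-U(y)\big)^2$$
for one particular $\kappa$ (Lemma 5). The passage from concentration and regularization to cutoff is in the spirit of [8, 9]. We combine it with the Harris argument of Hairer and Mattingly [11] to obtain the window $O(n)$.

### Conventions and cited facts

Replacing $U$ by $U(\ell\,\cdot)$, we assume $\ell=1$. The constants $c,C>0$ depend only on the fixed parameters, and $n$ is large. The vector $\xi$ is standard Gaussian in $\mathbb R^n$, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable or vector. We write $W_p$ for Wasserstein distances and $\mathrm{KL}$ for relative entropy.

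**(F1)** For $1$-Lipschitz $f$, $\operatorname{Var}_\pi f\le1/m$ and $\pi(|f-\pi f|>s)\le2e^{-ms^2/2}$. Also $W_2^2(\mu,\pi)\le\frac2m\mathrm{KL}(\mu|\pi)$ and $\pi(|x|^2)\le n/m$. See [12].

The conductance profile of a $\mu$-reversible kernel $\mathsf S$ is
$$\Psi_{\mathsf S}(v)=\inf_{0<\mu(E)\le v}\ \mu(E)^{-1}\int_E\mathsf S(x,E^c)\,\mu(dx).$$

**(F2)** The spectral gap of $P$ is at least $c/n$, and $\Psi_P(v)^2\ge c\min\{1,n^{-1}\log(1/v)\}$ for $v\le1/2$. See [1, Theorem 1 and §§3–4].

**(F3)** If $\mathsf S$ is positive semidefinite and $s_j=\chi^2(\mu_0\mathsf S^j|\mu)\in[8,\infty)$, then $s_{j+1}\le\big(1-\frac14\Psi_{\mathsf S}(4/s_j)^2\big)s_j$. This is the Goel–Montenegro–Tetali inequality; see [1, §2].

## 2. The mean-field structure

Set
$$r(x)=|\nabla U(x)|/\sqrt n,\qquad b(x)=\Delta U(x)/n\in[m,L].$$
Both functions are $Cn^{-1/2}$-Lipschitz. Integration by parts gives $I:=\pi(r^2)=\pi(b)\in[m,L]$, and (F1) gives $\pi(r)=\sqrt I+O(1/n)$. Write $\theta=\theta(\sqrt I/2)$ and $\alpha_*=2\Phi(-\sqrt I/2)$.

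Let $\psi(t)=1\wedge e^{-t}$. For $r\ge0$ and $b>0$ define
$$A(r,b)=\mathbb E\,\psi(r\xi_1+b/2),\qquad G(r,b)=-\mathbb E\,\psi'(r\xi_1+b/2),\qquad \beta=2G/A .$$
The functions $A$ and $G$ are $\Gamma(r^2,b)$ and $\mathcal G(r^2,b)$ in [3]. The function $A$ is Lipschitz, and $A\ge\alpha_0:=\frac12e^{-L/2}$ when $b\le L$.

**Lemma 1.** *The function $\beta$ is smooth. For $b\in[m,L]$,*
$$c\le(1+r)\beta\le C,\qquad(1+r)|\nabla\beta|\le C.$$
*Moreover $A(r,r^2)=2\Phi(-r/2)$, $\beta(r,r^2)=1$ and $r^2\partial_b\beta(r,r^2)=\theta(r/2)\in(0,1)$.*

*Proof.* Let $\mathcal M(z)=\Phi(-z)/\varphi(z)=\int_0^\infty e^{-zt-t^2/2}dt$ and $u=b/(2r)$. Then
$$G=e^{(r^2-b)/2}\Phi(u-r)=\varphi(u)\mathcal M(r-u),\qquad A-G=\Phi(-u)=\varphi(u)\mathcal M(u).$$
So $A$ and $G$ are positive and smooth up to $r=0$. As $z\to\infty$, $\mathcal M(z)\sim1/z$ and $|\mathcal M'(z)|\le z^{-2}$. Thus $G\asymp1/r$ and $|\nabla G|\le C/r$ for large $r$, which gives the bounds.

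At $b=r^2$ we have $u=r/2$, $\beta=1$ and $\partial_u\beta=-\mathcal M'(u)/\mathcal M(u)>0$. Since $\mathcal M'=u\mathcal M-1$, this gives $r^2\partial_b\beta=\theta(u)>0$ and $1-\theta(u)=\mathcal M''(u)/\mathcal M(u)>0$. ∎

In particular, near $(\sqrt I,I)$,
$$\beta(r,b)-1=\big(\theta/I+O(|r^2-I|+|b-I|)\big)(b-r^2).\tag{1}$$
We abbreviate $\beta(x)=\beta(r(x),b(x))$, and similarly for $A$ and $G$. By Lemma 1, the field $F=-\frac12\beta\nabla U$ is globally $C$-Lipschitz and satisfies $|F|\le C\sqrt n$. Let $S_t$ be the semigroup of
$$dZ_t=F(Z_t)\,dt+dB_t.$$

### The chain of accepted states

Let $H_x(z)=U(x+z/\sqrt n)-U(x)$ and $v_x=\nabla U(x)/\sqrt n$. The acceptance probability is $\alpha(x)=\mathbb E\psi(H_x(\xi))$. Since $H_x(z)\le v_x\cdot z+L|z|^2/(2n)$, symmetry and Jensen's inequality give $\alpha\ge\alpha_0$.

The accepted states form a Markov chain $(Y_j)$ with kernel $Q$. From $x$ it moves to $x+\zeta/\sqrt n$, where $\zeta$ has density
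$$q_x(z)=\psi(H_x(z))\varphi_n(z)/\alpha(x)$$
and $\varphi_n$ is the density of $\xi$. It is reversible for $\tilde\pi=\alpha\pi/\pi(\alpha)$, and $\alpha_0\pi\le\tilde\pi\le\pi/\alpha_0$.

The Dirichlet form of $Q$ is that of $P$ divided by $\pi(\alpha)$, and $\tilde\pi\le\pi/\pi(\alpha)$. So the spectral gap and the conductance of each set are at least as large for $Q$ as for $P$. Both operators are positive semidefinite, because $\min\{e^{-U(x)},e^{-U(y)}\}\,e^{-n|x-y|^2/2}$ is a product of positive semidefinite kernels.

**Lemma 2.** *For every $x\in\mathbb R^n$, the processes $Y$ and $Z$ started at $x$ can be coupled so that $\|Y_{\lfloor nt\rfloor}-Z_t\|_2\le Ce^{Ct}$. For $1$-Lipschitz $f$,*
$$\|f(Z_t)-S_tf(x)\|_2+\|f(Y_{\lfloor nt\rfloor})-S_tf(x)\|_2\le Ce^{Ct}.\tag{2}$$

*Proof.* The function $H_x(z)-v_x\cdot z$ has gradient at most $L|z|/n$. By the Gaussian Poincaré inequality its variance is at most $L^2/n$. Its mean is
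$$\frac n2\int_0^{1/n}\mathbb E\,b(x+\sqrt s\,\xi)\,ds=\frac{b(x)}2+O(n^{-1/2}).$$
Therefore
$$\|H_x(\xi)-v_x\cdot\xi-b(x)/2\|_2\le Cn^{-1/2}.\tag{3}$$
Now use that $\psi$ is $1$-Lipschitz, Bessel's inequality $|\mathbb E[\xi g(\xi)]|\le\|g(\xi)\|_2$, and Gaussian integration by parts. They give
$$|\alpha(x)-A(x)|+\big|\mathbb E[\xi\psi(H_x(\xi))]+G(x)v_x\big|\le Cn^{-1/2}.\tag{4}$$
As $|Gv_x|\le C$, the mean of $q_x$ is $F(x)/\sqrt n+O(n^{-1/2})$ in Euclidean norm.

Since $q_x\le\varphi_n/\alpha_0$, Talagrand's inequality gives $W_2(q_x,\varphi_n)\le C$. At each step, couple $\zeta_{j+1}$ optimally, given the past, with $\xi_{j+1}=\sqrt n(B_{(j+1)/n}-B_{j/n})$. Split $\zeta_{j+1}-\xi_{j+1}$ into its conditional mean and a martingale difference with bounded second moment. This yields
$$Y_j=x+\frac1n\sum_{i<j}F(Y_i)+B_{j/n}+\mathcal R_j,\qquad\|\mathcal R_j\|_2\le C\big(j/n+\sqrt{j/n}\big).$$
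Also $\|Z_t-Z_{\lfloor nt\rfloor/n}\|_2\le C$. Gronwall's lemma gives the first claim.

Finally, $Z_t$ is a $Ce^{Ct}$-Lipschitz function of $B$ in the Cameron–Martin norm. The Gaussian Poincaré inequality then gives (2). ∎

## 3. Regularization and contraction

The next proof spreads a shift over many steps, as in the shifted composition method of Altschuler and Chewi [13].

**Lemma 3.** *For all $x,y\in\mathbb R^n$,*
$$\mathrm{KL}\big(Q^n(x,\cdot)\,|\,Q^n(y,\cdot)\big)\le C(1+|x-y|^2)\Big(1+\frac{|x|^2+|y|^2}n\Big).$$

*Proof.* For $s\in\mathbb R^n$ we have $q_y(\cdot-s)\propto q_xe^{-g}$, where
$$g(z)=\tfrac12|z-s|^2-\tfrac12|z|^2+H_y(z-s)_+-H_x(z)_+ .$$
Using $\log t\le t-1$ and $e^{-g}-1+g\le\frac12g^2(1+e^{-g})$, we get
$$\mathrm{KL}(q_x|q_y(\cdot-s))=q_x(g)+\log q_x(e^{-g})\le\frac{\|g(\xi)\|_2^2+\|g(\xi+s)\|_2^2}{2\alpha_0}.$$
By (3), $\|H_x(\xi)-H_y(\xi)\|_2\le C(1+|x-y|)/\sqrt n$. Also $|\nabla H_x(z)|\le r(x)+L|z|/n$. Hence
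$$\mathrm{KL}(q_x|q_y(\cdot-s))\le C\frac{1+|x-y|^2}n+C|s|^2\big(1+|s|^2+r(x)^2+r(y)^2\big).\tag{5}$$

Let $Y'$ be the chain started at $y$, and put $\tilde Y_j=Y_j'-(1-j/n)(y-x)$. Then $\tilde Y_0=x$ and $\tilde Y_n=Y_n'$. From state $z$ at step $j$, the rescaled increment of $\tilde Y$ has density $q_{z+(1-j/n)(y-x)}(\cdot-s)$, with $s=(y-x)/\sqrt n$.

Apply the chain rule for relative entropy to the paths of $Y$ and $\tilde Y$, and bound each of the $n$ terms by (5). Since $r(z)\le L|z|/\sqrt n$, and $\mathbb E|Y_j|^2\le C(|x|^2+n)$ for $j\le n$ by Lemma 2, the claim follows. ∎

**Lemma 4.** *For each $\delta>0$ there is $T_0(\delta)$ such that, for $n\ge n_0(\delta)$, $x\in\mathcal B$, $t\ge T_0(\delta)$ and $1$-Lipschitz $f$,*
$$|S_tf(x)-\pi f|\le\delta\sqrt n+Ce^{Ct}.$$

*Proof.* Average Lemma 3 over $y\sim\tilde\pi$. By convexity, $\mathrm{KL}(Q^n(x,\cdot)|\tilde\pi)\le Cn$. Markov's inequality for the positive part of the log-density gives a probability measure $\mu$ with
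$$Q^n(x,\cdot)\ge\tfrac34\mu,\qquad d\mu/d\tilde\pi\le e^{Cn}.$$

Let $\eta=\min\{1,m\delta^2/4\}$ and $s_j=\chi^2(\mu Q^j|\tilde\pi)$, a non-increasing sequence. By (F2) and (F3), $s_{j+1}\le(1-c\eta)s_j$ as long as $s_j\ge e^{\eta n}$. So $s_j\le e^{\eta n}$ for all $j\ge Cn/\eta$.

For $E=\{|f-\pi f|>\delta\sqrt n\}$ and such $j$, (F1) gives $\mu Q^j(E)^2\le(1+s_j)\tilde\pi(E)=o(1)$. Thus $\mathbb P(Y_{\lfloor nt\rfloor}\notin E)\ge1/2$ for $t\ge2+C/\eta$. Comparing with (2) proves the lemma. ∎

**Lemma 5.** *For every sufficiently large fixed $T$, all $n\ge n_0(T)$ and all $x,y\in\mathcal B$,*
$$W_2\big(S_T(x,\cdot),S_T(y,\cdot)\big)\le\tfrac14|x-y|.$$

*Proof.* Run $Z$ and $Z'$ from $x$ and $y$ with the same Brownian motion. In this proof a prime denotes evaluation at $Z'$. Put
$$D=Z-Z',\qquad w=\frac{U(Z)-U(Z')}{\sqrt n},\qquad \kappa=\frac{\theta}{(1-\theta)I},\qquad\mathcal V=|D|^2+\kappa w^2 .$$
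Strong convexity gives
$$D\cdot\nabla U(Z')+\tfrac m2|D|^2\le\sqrt n\,w\le D\cdot\nabla U(Z)-\tfrac m2|D|^2 .$$
In particular $|w|\le\max(r,r')|D|$.

Let $\mathcal L$ be the generator of the pair and let $\omega=b-\beta r^2$. The last display and Itô's formula give
$$\mathcal L|D|^2\le-\tfrac m2(\beta+\beta')|D|^2-\sqrt n\,w(\beta-\beta'),$$
$$\mathcal Lw^2=\sqrt n\,w(\omega-\omega')+|\nabla U(Z)-\nabla U(Z')|^2/n .$$
Therefore, with $\Lambda=\beta-\kappa\omega$,
$$\mathcal L\mathcal V\le-\Big(\frac m2(\beta+\beta')-\frac{\kappa L^2}n\Big)|D|^2-\sqrt n\,w(\Lambda-\Lambda').\tag{6}$$
At the point $(r,b)=(\sqrt I,I)$, equation (1) gives
$$d\beta=\frac\theta I\,d(b-r^2),\qquad d\omega=(1-\theta)\,d(b-r^2).$$
Our choice of $\kappa$ therefore makes **the gradient of $\Lambda$ vanish at equilibrium**.

Call a point *balanced* if $|r-\sqrt I|+|b-I|\le\delta$. If $Z$ and $Z'$ are both balanced, then $|\Lambda-\Lambda'|\le C\delta|D|/\sqrt n$ and $\beta,\beta'\ge1-C\delta$. Fix $\delta$ so small that in this case (6) gives
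$$\mathcal L\mathcal V\le-\tfrac m2|D|^2\le-c\mathcal V.$$
At arbitrary points, Lemma 1 gives $|\nabla\Lambda|\le C(1+r)$, and hence
$$\mathcal L\mathcal V+c\mathcal V\le C(1+r+r')^2|D|^2.$$

Since $F$ is Lipschitz and $|F|\le C\sqrt n$, we have $|D_t|\le e^{Ct}|x-y|$ surely and $\mathbb E(1+r+r')^4\le Ce^{Ct}$. Apply Lemma 4 and (2) to $\sqrt n\,r$ and $\sqrt n\,b$. They give a constant $T_1$ such that, for $t\ge T_1$, both points are balanced except with probability $Ce^{Ct}/n$. By Cauchy–Schwarz,
$$\frac d{dt}\mathbb E\mathcal V_t\le-c\,\mathbb E\mathcal V_t+Ce^{Ct}n^{-1/2}|x-y|^2\qquad(t\ge T_1).$$
Also $\mathbb E\mathcal V_{T_1}\le C|x-y|^2$. Thus
$$\mathbb E|D_T|^2\le C\big(e^{-c(T-T_1)}+e^{CT}n^{-1/2}\big)|x-y|^2.$$
Choose first $T$ and then $n$ large. ∎

## 4. Cutoff for the accepted states

Fix an integer $T\ge T_0\big((R-m^{-1/2})/2\big)$ for which Lemma 5 holds. Let $\Pi$ be the Euclidean projection onto $\mathcal B$. For $x\in\mathcal B$, let $K(x,\cdot)$ be the law of $\Pi Y_{Tn}$ when $Y_0=x$.

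Lemma 4 and (2), with $f=|\cdot|$, give $Q^{Tn}(x,\mathcal B^c)\le C/n$. Hence
$$\mathrm{TV}\big(K^k(x,\cdot),Q^{kTn}(x,\cdot)\big)\le Ck/n.\tag{7}$$
Next use Lemmas 2, 3 and 5, together with the Bretagnolle–Huber inequality $\mathrm{TV}\le1-\frac12e^{-\mathrm{KL}}$. There is $C_1\ge1$ such that, for $x,y\in\mathcal B$ and $1$-Lipschitz $f$,
$$\begin{aligned}W_1(K(x,\cdot),K(y,\cdot))&\le\tfrac14|x-y|+C_1,\\ \mathrm{TV}(K(x,\cdot),K(y,\cdot))&\le1-\tfrac12e^{-C_1(1+|x-y|^2)},\\ \operatorname{Var}_{K(x,\cdot)}f&\le C_1^2.\end{aligned}\tag{8}$$

Set $p=\frac12e^{-C_1(1+64C_1^2)}$, $\gamma=p/(2C_1)$ and $\rho=1-p/2$. For functions and probability measures on $\mathcal B$, define
$$[f]=\sup_{x\ne y}\frac{|f(x)-f(y)|}{1+\gamma|x-y|},\qquad\mathsf d(\mu,\mu')=\sup_{[f]\le1}|\mu f-\mu'f| .$$
Then
$$\max(\mathrm{TV},\gamma W_1)\le\mathsf d\le1+\gamma W_1,\qquad\mathsf d\le C\sqrt n\,\mathrm{TV}.\tag{9}$$

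**Lemma 6.** *We have $[Kf]\le\rho[f]$ and $\operatorname{Var}_{K^k(x,\cdot)}f\le[f]^2/(1-\rho^2)$ for all $k$ and $x$.*

*Proof.* Let $[f]\le1$ and $f_1(x)=\inf_y\{f(y)+\gamma|x-y|\}$. Then $f_1$ is $\gamma$-Lipschitz and $0\le f-f_1\le1$. By (8),
$$|Kf(x)-Kf(y)|\le\gamma\big(\tfrac14|x-y|+C_1\big)+\mathrm{TV}(K(x,\cdot),K(y,\cdot)).$$
If $|x-y|\le8C_1$, the last term is at most $1-p$. Otherwise $\frac14|x-y|+C_1\le\frac12|x-y|-C_1$. In both cases the right side is at most $\frac\gamma2|x-y|+1-\frac p2$. This proves the contraction.

The same decomposition shows that $f$ has standard deviation at most $\gamma C_1+\frac12\le1$ under $K(x,\cdot)$. The martingale decomposition of the variance now gives $\operatorname{Var}_{K^k(x,\cdot)}f\le\sum_{i<k}[K^if]^2$. ∎

Thus $K$ contracts the complete metric $\mathsf d$. It has a unique invariant law $\hat\pi$, which satisfies the same variance bound. Integrate (7) over $x\sim\tilde\pi$, with $k$ a large multiple of $\log n$, and use $\tilde\pi(\mathcal B^c)\le Ce^{-cn}$. This gives
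$$\mathrm{TV}(\hat\pi,\tilde\pi)\le C\log n/n.\tag{10}$$

Put $\mathsf d_x(k)=\mathsf d(K^k(x,\cdot),\hat\pi)\le C\sqrt n\rho^k$ and
$$k_x=\min\{k:\mathsf d_x(k)\le1\}\le C\log n.$$
Contraction gives $\mathsf d_x(k_x+s)\le\rho^s$, and $\mathsf d_x(k_x-s)\ge\rho^{1-s}$ for $1\le s\le k_x$. Chebyshev's inequality and Lemma 6 give
$$\mathrm{TV}(K^k(x,\cdot),\hat\pi)\ge1-C/\mathsf d_x(k)^2.$$
So for each fixed integer $s\ge1$, uniformly in $x\in\mathcal B$,
$$\begin{aligned}\mathrm{TV}\big(Q^{(k_x+s)Tn}(x,\cdot),\tilde\pi\big)&\le\rho^s+o(1),\\ \mathrm{TV}\big(Q^{(k_x-s)Tn}(x,\cdot),\tilde\pi\big)&\ge1-C\rho^{2s}-o(1)\quad\text{if }s\le k_x.\end{aligned}\tag{11}$$

## 5. Proof of Theorem 1

Let $(X_k)$ be the Metropolis chain and $\tau_j$ the time of its $j$th acceptance, so that $Y_j=X_{\tau_j}$.

**Lemma 7.** *Uniformly in $x\in\mathcal B$, with probability $1-o(1)$,*
$$\max_{j\le n\log^2n}|\tau_j-j/\alpha_*|\le Cn.$$

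*Proof.* The function $f=\sqrt n\,|A-\alpha_*|$ is $C$-Lipschitz and takes values in $[0,\sqrt n]$. By (F1) and Lemma 1, $\tilde\pi f\le C$.

Write $j=kTn+i$ with $0\le i<Tn$, and let $g=S_{i/n}f$. This function is also $C$-Lipschitz with values in $[0,\sqrt n]$. By (2), $\|f(Y_j)-g(Y_{kTn})\|_2\le C$ for every initial law. A stationary start gives $\tilde\pi g\le C$, and then (10) gives $\hat\pi g\le C$.

Under $K^k(x,\cdot)$, the function $g$ therefore has mean at most $C+C\sqrt n\rho^k$ and variance at most $C$. With (7) we obtain
$$\mathbb E\big(f(Y_j)-C\sqrt n\rho^k\big)_+\le C\qquad(j\le n\log^2n).$$
By (4), $|1/\alpha-1/\alpha_*|\le C(1+f)/\sqrt n$. Hence $\sum_{j\le n\log^2n}|1/\alpha(Y_j)-1/\alpha_*|$ is at most $Cn$ plus a non-negative variable of mean $O(\sqrt n\log^2n)$.

Given $Y$, the holding times are independent geometric variables with means $1/\alpha(Y_j)$ and bounded variances. Markov's inequality and Kolmogorov's maximal inequality finish the proof. ∎

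The clock is not independent of the position. We handle this with a maximal function, following an idea of Basu, Hermon and Peres [14].

Let $(\mathsf S,\mu)$ be $(P,\pi)$ or $(Q,\tilde\pi)$. For a set $E$, put
$$g^{\mathsf S}_{E,k}(y)=\sup_{i\ge k}|\mathsf S^i(y,E)-\mu(E)|\in[0,1].$$
Almost everywhere, this is at most $\sum_{i\ge k}|(\mathsf S^i-\mathsf S^{i+1})1_E|$. On centered functions, $\mathsf S$ has spectrum in $[0,1-c/n]$. The function $z^i(1-z)$ is increasing on this interval when $i\ge n/c$. Summing over $i$ gives
$$\|g^{\mathsf S}_{E,sn}\|_{L^2(\mu)}\le e^{-cs}\qquad(s\ge1/c).\tag{12}$$
Fix an integer $s\ge1/c$.

*Upper bound.* Let $j=(k_x+s)Tn$ and $k\ge j/\alpha_*+Cn+sn$. By Lemma 7, $\tau_j\le k-sn$ with probability $1-o(1)$. The strong Markov property, (11) and (12) give, for every $E$,
$$|P^k(x,E)-\pi(E)|\le\mathbb E\,g^P_{E,sn}(Y_j)+o(1)\le\rho^s+Ce^{-cs}+o(1).$$

*Lower bound.* Let $j=(k_x-s)Tn$ and $0\le k<(j-sn)/\alpha_*-Cn$. With probability $1-o(1)$, fewer than $j-sn$ proposals have been accepted by time $k$. Given the past at time $k$, the later accepted states form a $Q$-chain started at $X_k$. So for every $E$,
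$$|Q^j(x,E)-\tilde\pi(E)|\le\mathbb E\,g^Q_{E,sn}(X_k)+o(1)\le\mathrm{TV}(P^k(x,\cdot),\pi)+Ce^{-cs}+o(1).$$
By (11), $\mathrm{TV}(P^k(x,\cdot),\pi)\ge1-Ce^{-cs}-o(1)$.

Taking $s$ to be a large multiple of $\log(1/\varepsilon)$, we conclude that for $n\ge n_0(\varepsilon)$
$$t_x(\varepsilon),\ t_x(1-\varepsilon)=\frac{Tnk_x}{\alpha_*}+O\big(n\log(1/\varepsilon)\big).\tag{13}$$
This proves (a).

*Proof of (b).* For every $z\in\mathbb R^n$,
$$n=\pi\big((x-z)\cdot\nabla U\big)\le\big(nI\,\pi(|x-z|^2)\big)^{1/2}.$$
Also $\pi(|x-\Pi x|^2)\le\operatorname{Var}_\pi|x|\le1/m$. So the coordinates of $\Pi$ have total variance at least $cn$ under $\tilde\pi$. Their total Dirichlet energy is at most $\frac12\mathbb E|Y_1-Y_0|^2\le C$. Jensen's inequality for the sum of their spectral measures gives
$$\int|Q^j\Pi-\tilde\pi\Pi|^2\,d\tilde\pi\ge cn(1-C/n)^{2j}.$$

Take $j=kTn$ and $k=\lfloor c_1\log n\rfloor$, with $c_1>0$ so small that the right side exceeds $n^{3/4}$. Let $f=|K^k\Pi-\hat\pi\Pi|$. By (7), (10) and $|\Pi|\le R\sqrt n$, we have $\hat\pi(f^2)\ge n^{3/4}-C\log n$.

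Lemma 6, applied to linear functions, gives $[f]\le1/\gamma$. Hence $\operatorname{Var}_{\hat\pi}f\le C$, and $f\ge n^{1/4}$ on a set of $\hat\pi$-measure $1-o(1)$. By (10) this set also has $\pi$-measure $1-o(1)$. On it $\mathsf d_x(k)\ge\gamma f(x)>1$, so $k_x>k$. Now (13) gives (b). ∎

## 6. Proof of Theorem 2

Rescaling to $\ell=1$ multiplies $I$ and $\lambda$ by $\ell^2$ and preserves $h\lambda$. After rescaling, $h=\alpha_*$. By (13), it suffices to prove
$$T\sup_{x\in[-a,a]^n}k_x=\lambda^{-1}\log n+O(1).\tag{14}$$

### 6.1 Propagation of chaos, uniformly in time

Let $\mu_0^1,\dots,\mu_0^n$ be laws on $[-a,a]$ whose Poincaré constants are bounded by a fixed number. Dirac masses are allowed. Consider independent processes with these initial laws and
$$d\bar X^i_t=-\tfrac12\beta_tV'(\bar X^i_t)\,dt+dB^i_t,\qquad\beta_t=\beta(r_t,b_t).$$
Here $\mu^i_t$ is the law of $\bar X_t^i$, $\mu_t=\frac1n\sum_i\mu^i_t$, $r_t^2=\mu_t(V'^2)$ and $b_t=\mu_t(V'')$. The equation for $\mu_t$ is a deterministic time change of the nonlinear equation of [3, Theorem 1], so it has a unique solution. Write $\bar\mu_t=\bigotimes_i\mu^i_t$.

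By Lemma 1, $s_t=\mu_t(x^2)$ satisfies $\dot s_t\le1-cs_t/(1+\sqrt{s_t})$. So $s_t\le C_2(V,a)$ and $\beta_t\ge c$. Consequently $\bar X_t$ is a $1$-Lipschitz function of $\bar X_0$ and a $C$-Lipschitz function of $B$, uniformly in $t$. Hence
$$\operatorname{Var}_{\bar\mu_t}f\le C\quad\text{for all }t\text{ and all $1$-Lipschitz }f.\tag{15}$$
We use Sections 3–5 with a radius $R>\max(a,m^{-1/2},\sqrt{C_2})$.

**Lemma 8.** *Uniformly in $k$ and $t$,*
$$\mathsf d(\bar\mu_0K^k,\hat\pi)=\gamma W_1(\bar\mu_{kT},\pi)+O(1),\qquad e_t:=|r_t^2-I|+|b_t-I|\le Ce^{-ct}.$$

*Proof.* By (15), $\|\beta(\bar X_t)-\beta_t\|_2\le Cn^{-1/2}$. So the drift of $\bar X_t$ differs from $F(\bar X_t)$ by $O(1)$ in $L^1$. Also $\mathbb E|\bar X_t-\Pi\bar X_t|\le C$ by (15).

Let $\hat\mu_t$ be the law of $\Pi\bar X_t$. Gronwall's lemma and Lemma 2 give $W_1(\hat\mu_tK,\hat\mu_{t+T})\le C$. Summing these errors with (9) and Lemma 6, we get
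$$\mathsf d(\hat\mu_tK^k,\hat\mu_{t+kT})\le C/(1-\rho).$$
Moreover $W_1(\hat\pi,\pi)\le C$, by (10), (F1) and $\tilde\pi\le\pi/\alpha_0$. With (9), this proves the first claim.

Letting the starting time range over $[0,T)$, we also obtain $W_1(\bar\mu_t,\pi)\le C+C\sqrt ne^{-ct}$ for all $t$. Testing against $r$ and $b$ gives $e_t\le Cn^{-1/2}+Ce^{-ct}$. Repeating each initial law $N$ times replaces $n$ by $Nn$ without changing $\mu_t$. Let $N\to\infty$. ∎

### 6.2 An energy inequality

The following is an $L^2$ counterpart of the entropy computation in [4]. Let $\|\cdot\|$ be the norm of $L^2(\nu)$. Put
$$J(f)=\nu(V'f'),\qquad\mathcal E(f,g)=\nu(f'g')-\frac\theta IJ(f)J(g).$$
Since $J(f)^2\le I\|f'\|^2$, we have $(1-\theta)\|f'\|^2\le\mathcal E(f,f)\le\|f'\|^2$.

The identity $\nu(V'^2f^2)=\nu(V''f^2)+2\nu(V'ff')$ implies
$$\|V'f\|\le2\|f'\|+\sqrt L\,\|f\|.\tag{16}$$
With the Poincaré inequality, this gives $\|f\|+\|V'f\|\le C\|f'\|$ for centered $f$. It also shows that $H^1(\nu)$ embeds compactly in $L^2(\nu)$. So $\lambda>0$, and the infimum is attained at a centered $f_*$ with $\|f_*\|=1$. This minimizer satisfies $\mathcal E(f_*,g)=\lambda\nu(f_*g)$ for all $g\in H^1(\nu)$.

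Write $\mu^i_t=(1+g^i_t)\nu$ and $g_t=\frac1n\sum_ig^i_t$. Consider a time interval on which $e_t\le e_*$, a small constant depending only on $V$. Suppose that all $g^i$ lie in $L^2(\nu)$ at its left endpoint. The weak Fokker–Planck equation is
$$2\frac d{dt}\nu(fg^i_t)=-\nu\big(f'(g_t^i)'\big)-(\beta_t-1)\big[J(f)+\nu(V'f'g^i_t)\big],\qquad f\in H^1(\nu).\tag{17}$$

We justify its use as follows. By (16), the associated form is bounded on $H^1(\nu)$ and satisfies Gårding's inequality when $|\beta_t-1|\le1/4$. Lions' theorem [15, Theorem 10.9] gives a solution in $C_tL^2\cap L^2_tH^1$, which may itself be used as a test function. To identify this solution with $g^i_t$, test against $(s,x)\mapsto\mathbb E[f(\bar X^i_t)\mid\bar X^i_s=x]$ for $f\in C_c^\infty$. This function solves the backward equation and has two bounded space derivatives.

Integration by parts gives $r_t^2-b_t=J(g_t)$. So (1) becomes
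$$\beta_t-1=-\big(\theta/I+O(e_t)\big)J(g_t).\tag{18}$$
Let $\Sigma_t=\frac1n\sum_i\|g^i_t\|^2$. Test (17) against $g^i_t$ and average over $i$. Using (16), (18) and $J(g_t)^2\le\frac1n\sum_iJ(g^i_t)^2$, we find
$$\dot\Sigma_t\le-(1-Ce_t)\frac1n\sum_i\mathcal E(g^i_t,g^i_t)\le-(1-Ce_t)\lambda\Sigma_t.\tag{19}$$
Here $C$ depends only on $V$, and we take $e_*$ so small that $Ce_*\le1/2$.

### 6.3 The upper bound in (14)

Let $\mu^i_0=\delta_{x_i}$ with $|x_i|\le a$. We first show that $\Sigma_{t_1}\le1$ for every sufficiently large constant $t_1$.

Let $X^*$ be the stationary solution of $dX^*=-\frac12V'(X^*)dt+dB^i$, and put $D=\bar X^i-X^*$. Then
$$\dot D_t=-\tfrac12\beta_t\big(V'(\bar X^i_t)-V'(X^*_t)\big)-\tfrac12(\beta_t-1)V'(X_t^*).$$
Since $\beta_t\ge c$ and $|\beta_t-1|\le Ce^{-ct}$, both $D_t$ and $\dot D_t$ have sub-Gaussian norm at most $Ce^{-ct}$.

On $[t,t+1]$, the process $X^*_s+(s-t)D_s$ starts with law $\nu$ and ends at $\bar X^i_{t+1}$. It solves the equation of $X^*$ with an additional drift $\vartheta_s$, whose sub-Gaussian norm is at most $Ce^{-ct}$. Girsanov's theorem and Cauchy–Schwarz give, for large $t$,
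$$1+\|g^i_{t+1}\|^2\le\Big(\mathbb E\exp\Big(3\int_t^{t+1}\vartheta_s^2\,ds\Big)\Big)^{1/2}\le2.$$

Choose $t_1$ so large that also $e_t\le e_*$ for $t\ge t_1$. Since $\int_0^\infty e_t\,dt\le C$, (19) gives $\Sigma_t\le Ce^{-\lambda t}$ for $t\ge t_1$. By (F1) and $\mathrm{KL}\le\chi^2$,
$$W_1^2(\bar\mu_t,\pi)\le\frac2m\sum_i\mathrm{KL}(\mu_t^i|\nu)\le\frac{2n}m\Sigma_t\le Cne^{-\lambda t}.$$
Lemma 8 gives $\mathsf d_x(k)\le C$ once $kT\ge\lambda^{-1}\log n$. By contraction, $Tk_x\le\lambda^{-1}\log n+C$.

### 6.4 The lower bound in (14)

We perturb $\nu$ in the direction $f_*$. Take a bounded centered $f_1$ with $\|f_1-f_*\|\le1/4$. For small $\eta>0$, let every coordinate have the initial law
$$\mu_0\propto(1+\eta f_1)1_{[-a_0,a_0]}\,\nu .$$
Choose $a_0=a_0(\eta)$ so large that $\|g_0-\eta f_*\|\le\eta/2$. This law has a density bounded above and below on an interval, so it satisfies a Poincaré inequality. Up to and including (20), constants depend only on $V$.

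By Cauchy–Schwarz, $e_t\le C\|g_t\|$. For small $\eta$, (19) and continuity therefore show that $e_t$ never reaches $e_*$. Then (19) gives $\|g_t\|^2\le4\eta^2e^{-\lambda t/2}$, so $\int_0^\infty e_t\,dt\le C\eta$. A second use of (19) gives
$$\|g_t\|^2\le C\eta^2e^{-\lambda t},\qquad\int_t^{t+1}\|g_s'\|^2ds\le C\eta^2e^{-\lambda t}.$$

By (16)–(18),
$$2\frac d{dt}\nu(f_*g_t)=-\mathcal E(f_*,g_t)+O(\|g_t'\|^2)=-\lambda\nu(f_*g_t)+O(\|g_t'\|^2).$$
Integrating, and fixing $\eta$ small enough, we obtain
$$e^{\lambda t/2}\nu(f_*g_t)\ge\eta/2-C\eta^2\ge\eta/4\qquad\text{for all }t\ge0.\tag{20}$$

Since $\|g_t\|\le C\eta e^{-\lambda t/2}$, a Lipschitz function $f_2$ close enough to $f_*$ in $L^2(\nu)$ satisfies $\nu(f_2g_t)\ge\frac\eta8e^{-\lambda t/2}$ for all $t$. Testing against $n^{-1/2}\sum_if_2(x_i)$ gives
$$W_1(\bar\mu_t,\pi)\ge c\sqrt n\,e^{-\lambda t/2}.$$
For $a\ge a_0$, convexity and Lemma 8 now give
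$$\sup_{x\in[-a,a]^n}\mathsf d_x(k)\ge\mathsf d(\bar\mu_0K^k,\hat\pi)\ge c\sqrt n\,e^{-\lambda kT/2}-C.$$
This exceeds $1$ when $kT\le\lambda^{-1}\log n-C'$. Thus (14) holds, and Theorem 2 is proved. ∎

## 7. Proof of Corollary 3

We return to general $\ell$, with $u=\ell\sqrt I/2$. Let
$$h_1(u)=u^2\Phi(-u),\qquad h_2(u)=(1-\theta(u))h_1(u)=u^2\,\mathbb E(\xi_1-u)_+^2.$$
Up to a constant factor, $h_2$ is the equilibrium value of the coefficient in the entropy dissipation bound of [4], which the authors of [4] proposed to maximize. We have
$$h\lambda=\frac8I\inf_{\operatorname{Var}_\nu f=1}\Big[\Big(\|f'\|^2-\frac{J(f)^2}I\Big)h_1(u)+\frac{J(f)^2}I\,h_2(u)\Big],$$
and both coefficients are non-negative.

By Prékopa's theorem and the factor $u^2$, both $h_1$ and $h_2$ are strictly log-concave. The maximum of $h_1$ is at $u_1\approx1.191$. Since $h_2'=2u\Phi(-u)(1-2\theta(u))$, the maximum of $h_2$ is at $u_2\approx0.925$. So $h\lambda$ is strictly increasing on $(0,u_2]$ and strictly decreasing on $[u_1,\infty)$. This proves the first claim.

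For the standard Gaussian, $J(f)=\nu((x^2-1)f)$. Hence $\mathcal E$ is diagonal in the Hermite basis, with eigenvalues $1,\ 2(1-\theta),\ 3,\ 4,\dots$ on centered functions. Therefore
$$h\lambda=8\min(h_1,2h_2)\le16\,h_2(u_2).$$
Equality holds exactly at $u_2$, where $h_1=2h_2$. Numerically, $h\lambda\approx1.215$ at $u_2$ and $h\lambda\approx1.107$ at $u_1$. ∎
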